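# Sampling edge colorings with $\Delta+O(\Delta^{23/24})$ colors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time sampler and an FPRAS for the proper $q$-edge-colorings of any simple graph of maximum degree $\Delta$ when $q\ge\Delta+C\Delta^{23/24}$. The best previous bound was $q\ge2\Delta+3$, and ours asymptotically matches Vizing's existence bound. The sampler swaps two colors along short paths. We also show that, for large $\Delta$, the Glauber dynamics mixes in polynomial time for every $q\ge2\Delta$, which is its exact ergodicity threshold.

## 1. Introduction

Let $G=(V,E)$ be a simple graph with $m\ge1$ edges and maximum degree at most $\Delta$. For $q\ge\Delta+1$, Vizing's theorem [Viz] gives a proper $q$-edge-coloring, and one can be found in polynomial time. We want to sample from the uniform distribution $\mu$ on these colorings.

### Previous results

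The *Glauber dynamics* picks a uniform edge and gives it a uniform color not used on adjacent edges. It was known to mix in polynomial time on all simple graphs in the following ranges.

| Number of colors | Source |
|---|---|
| $q\ge(10/3+o(1))\Delta$ | Abdolazimi, Liu and Oveis Gharan [ALO] |
| $q\ge2\Delta+O(\Delta/\log\Delta)$ | Wang, Zhang and Zhang [WZZ] |
| $q\ge2\Delta+3$ | Haqi [Haq]; independently Li and Oveis Gharan [LO] |

This chain can be reducible at $q=2\Delta-1$, as observed by Heinrich, Joffard, Noel and Parreau (see [WZZ, DKLP]). Take the $(\Delta-1)$-subsets of $[2\Delta-1]$ as vertices, join disjoint sets, and color each edge with the element in neither endpoint. Then no single edge can be recolored.

On trees, $\Delta+1$ colors suffice [DHP]. For general graphs, Carlson, Chen, Feng and Vigoda [CCFV] asked whether any efficient algorithm can sample with fewer than $2\Delta$ colors, or whether the problem is hard there. See also [DKLP].

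### New results

Put
$$\varepsilon=\frac{q-\Delta}{2q},\qquad \delta=10^{-4}\varepsilon^3,\qquad K=\lceil2/\delta\rceil+1\le 3/\delta .$$

We use a version of the *flip dynamics* of [WSK, Vig]. From a coloring $\sigma$, choose an edge $e$ and a color $c\in[q]$ uniformly. If $c\ne\sigma(e)$, consider the component containing $e$ of the subgraph colored $\sigma(e)$ or $c$. If it is a path with $k\le K$ edges, swap its two colors with probability $1/(2k)$. In all other cases do nothing.

**Theorem 1.** There is an absolute constant $C$ such that the following holds whenever $q\ge\Delta+C\Delta^{23/24}$. The flip dynamics is irreducible and has spectral gap at least $\delta/(4m)$. From any starting coloring, it is within total variation distance $\eta$ of $\mu$ after
$$O\big(\varepsilon^{-3}m\,(m\log q+\log(1/\eta))\big)$$
steps. There is also an FPRAS for the number of proper $q$-edge-colorings in this range.

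In particular, if $q\ge(1+\gamma)\Delta$ and $\Delta\ge\Delta_0(\gamma)$, each move changes $O_\gamma(1)$ edges and the relaxation time is $O_\gamma(m)$. The degree may be constant or may grow with $m$. The leading coefficient $1$ is best possible, since $\Delta$ colors are needed for a coloring to exist.

**Theorem 2.** There is an absolute constant $\Delta_0$ such that, for $\Delta\ge\Delta_0$ and $q\ge2\Delta$, the Glauber dynamics has spectral gap
$$\Omega\left(\frac{(q-2\Delta+1)^2}{q^2m}\right).$$
Its mixing time is therefore $O(\Delta^2m^2\log q)$.

By the example above, $2\Delta$ cannot be replaced by $2\Delta-1$. Both theorems concern a common palette $[q]$. We make no claim for arbitrary lists, and we do not prove $O(m\log m)$ mixing.

### Method

We use the discrete Bochner method of Boudou, Caputo, Dai Pra and Posta [BCDP]. As shown in [Haq, LO], it gives a spectral gap when every edge has several available colors in every coloring. We reuse their estimate for pairs of single-edge moves.

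Below $2\Delta$ this hypothesis fails, and arbitrarily large regions can be frozen. Our approach is to use the squared second differences in the Bochner identity, which those arguments discard. We prove a Hardy-type inequality (Proposition 3) showing that these terms pay for all edges with few available colors. Its proof uses a Lyapunov function that sums over clusters of edges.

Several ingredients have known antecedents. Replacing pointwise curvature by positivity of a Schrödinger operator is familiar in geometry [ER]. Deriving functional inequalities from Lyapunov functions is standard [BBCG]. The recolorings in Section 3 combine a short Vizing fan with a possibly truncated alternating path, as in edge-coloring algorithms such as [DHZ].

## 2. Conventions

Sections 3 and 4 assume only that
$$q\ge C_0\,\delta^{-8}\tag{1}$$
for a sufficiently large absolute constant $C_0$.

The hypothesis of Theorem 1 implies (1) when $C$ is large. Indeed, if $q\le2\Delta$ then $q\varepsilon^{24}\ge C^{24}/2^{47}$. If $q\ge2\Delta$ then $\varepsilon\ge1/4$, so (1) only asks that $q$ exceed an absolute constant. The latter observation also covers Theorem 2.

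Let $\sigma$ be a proper coloring of some of the edges from a palette $\Gamma\subseteq[q]$. Write $M_\sigma(x)$ for the set of colors of $\Gamma$ missing at the vertex $x$. For any edge $e=uv\in E$, colored or not, put
$$A_\sigma(e)=M_\sigma(u)\cap M_\sigma(v),\qquad \ell_\sigma(e)=|A_\sigma(e)|.$$
Call $e$ *tight* if $\ell_\sigma(e)\le\delta q$.

A *flip* of $\sigma$ consists of two colors $a,b\in\Gamma$ and a component of the $\{a,b\}$-colored subgraph that is a path with between $1$ and $K$ edges. Performing the flip swaps $a$ and $b$ on this path. Let $\mathrm{Fl}(\sigma)$ be the set of flips. A vertex and two colors determine a component, so:

> **(F)** At most $q-1$ flips of $\sigma$ contain a given vertex and use a given color.

## 3. A Hardy inequality for tight edges

Fix $E'\subseteq E$ and a palette $\Gamma\subseteq[q]$ with $|\Gamma|\ge q-2$. Let $X$ be the set of proper colorings $E'\to\Gamma$. In each of them, every vertex misses at least $2\varepsilon q-2\ge\varepsilon q$ colors.

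**Proposition 3.** For every $e_0\in E$ and every $h:X\to\mathbb R$,
$$\sum_{\sigma:\ e_0\text{ tight}}h(\sigma)^2\le\frac{28}{\delta q^2}\sum_{\sigma\in X}\sum_{\varphi\in\mathrm{Fl}(\sigma)}\big(h(\varphi\sigma)-h(\sigma)\big)^2+\frac1q\sum_{\sigma\in X}h(\sigma)^2 .$$

### 3.1 Shifts

Consider an oriented path $x_0x_1\dots x_k$ in $E'$ with distinct vertices and $1\le k\le K$. Write $e_j=x_{j-1}x_j$. Let $c_0,\dots,c_k$ be colors with $c_{j-1}\ne c_j$. Suppose $\sigma,\tau\in X$ agree off the path and
$$\sigma(e_j)=c_{j-1},\qquad\tau(e_j)=c_j\qquad(1\le j\le k).$$
An inner vertex $x_j$ is a *turn* if $c_{j-1}\ne c_{j+1}$. These data form a *shift* from $\sigma$ to $\tau$ if:

- **(S1)** there is no turn other than possibly $x_1$ and $x_{k-1}$;
- **(S2)** $\sum_{j=3}^{k-2}\ell_\sigma(e_j)\le q$.

A shift with $t$ turns has *weight* $q^{-t}$. Let $W(\sigma,\tau)$ be the total weight of the shifts from $\sigma$ to $\tau$.

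Say that $x$ *acquires* the color $s$ if $s\in M_\sigma(x)\setminus M_\tau(x)$. The vertex $x_0$ acquires $c_1$, the vertex $x_k$ acquires $c_k$, and a turn $x_j$ acquires $c_{j+1}$. No other color is acquired, and all other vertices keep their missing sets. In particular, the sum in (S2) is the same for $\sigma$ and $\tau$. Reversing the path and the color sequence therefore gives a shift from $\tau$ to $\sigma$ of the same weight. Thus $W$ is symmetric.

If $x_j$ is a turn, recoloring only $e_{j+1},\dots,e_k$ already gives a proper coloring. At $x_j$ this holds because $c_{j+1}\in M_\sigma(x_j)$. At any other vertex the result agrees with $\sigma$ or with $\tau$.

A shift without turns performs a flip. Hence, cutting at the turns, a shift with $t$ turns is a sequence of $t+1$ flips, performed from the last segment to the first. The two flips meeting at a turn $x_j$ both use the color $c_j$.

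**Lemma 4.** For every $h:X\to\mathbb R$,
$$\sum_{\sigma,\tau}W(\sigma,\tau)\big(h(\tau)-h(\sigma)\big)^2\le28\sum_\sigma\sum_{\varphi\in\mathrm{Fl}(\sigma)}\big(h(\varphi\sigma)-h(\sigma)\big)^2 .$$

*Proof.* Fix $t\in\{0,1,2\}$, a transition $(\sigma,\varphi)$, and one of the $t+1$ positions in the sequence. At most $2q^t$ shifts with $t$ turns use this transition in this position. Indeed, it has two orientations. Each successive neighboring flip, or its inverse, is a flip of a known coloring that contains a known vertex and uses a known color, so (F) applies.

By Cauchy–Schwarz along each sequence, the inequality holds with constant $\sum_{t=0}^2 2(t+1)^2=28$. ∎

The next bound must be independent of $K$. This is the purpose of (S2).

**Lemma 5.** Fix $\sigma\in X$, a vertex $x$ and a color $s$. The shifts from $\sigma$ in which $x$ acquires $s$ have total weight at most $24q$.

*Proof.* Call a shift a *tail* if it has no turn other than possibly $x_{k-1}$.

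We first show that the tails with given $x_0,c_0,c_1$ have total weight at most $6$. Their paths are initial segments of the maximal $\{c_0,c_1\}$-alternating path from $x_0$. At most one of them has no turn. Each of the others has weight $1/q$ and is determined by its length $k$ and a color $c_k\in A_\sigma(e_k)$. If $k^*$ is the largest length that occurs, (S2) gives $\sum_{j\le k^*}\ell_\sigma(e_j)\le5q$. This proves the bound $6$.

The tails in which $x$ acquires $s$ are of three kinds.

- $x=x_0$ and $s=c_1$. Choosing $c_0$ shows that the weight is at most $6q$.
- There is no turn, $x=x_k$ and $s=c_k$. By (F), the weight is at most $q$.
- There is a turn, $x\in\{x_{k-1},x_k\}$ and $s=c_k$. There are at most $2q$ choices for the oriented edge $e_k$ and at most $q$ for $e_{k-1}$. Following the alternating path backwards to its end determines the rest. The weight is at most $2q^2/q=2q$.

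These add up to at most $9q$.

A shift that is not a tail has $k\ge3$ and a turn at $x_1$. Dropping $e_1$ gives a tail from $\sigma$ with $q$ times the weight, in which every vertex other than $x_0$ acquires the same color as before. Each tail arises from at most $q$ shifts in this way. So the non-tails with $x\ne x_0$ contribute at most $9q$.

For the non-tails with $x=x_0$ and $s=c_1$, choose $x_1$ and $c_2$ and apply the bound $6$. They contribute at most $q^2\cdot6/q=6q$. The total is at most $24q$. ∎

### 3.2 Clusters and their drift

Two edges of $G$ are *near* if they have endpoints at distance at most $K$ in $G$. A *cluster* is a matching $S\subseteq E$ that contains $e_0$ and is connected under nearness. Put
$$\Lambda_S(\sigma)=\sum_{e\in S}\ell_\sigma(e).$$

An *extension* of $S$ at $\sigma$ is a tight edge that is vertex-disjoint from $S$ and near some edge of $S$. Adding an extension to $S$ gives a cluster. Let $n_S(\sigma)$ be the number of extensions.

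A shift from $\sigma$ to $\tau$ is *helpful* for $S$ if $A_\tau(e)\supsetneq A_\sigma(e)$ for some $e\in S$.

**Lemma 6.** The total weight $W_+$ of the helpful shifts from $\sigma$ satisfies
$$\tfrac12W_+\ge2497\,\delta q^2|S|-\tfrac12q\,\Lambda_S(\sigma)-\delta q^2n_S(\sigma).$$

*Proof.* We omit $\sigma$ from the notation. Orient each edge of $S$. A *probe* for $e=(u,v)\in S$ is a triple $(w,a,c)$ such that
$$uw\in E',\qquad b:=\sigma(uw)\in M(v),\qquad a\in M(u)\setminus M(v),\qquad c\in M(w)\setminus\{a\}.$$
The aim is to make $a$ missing at $w$ and then recolor $uw$ with $a$. This adds $b$ to $A(e)$.

*Step 1: counting probes.* Each $b\in M(v)\setminus M(u)$ gives a different vertex $w$, because $G$ is simple. So the number of probes for $e$ is at least
$$\max\{\varepsilon q-\ell(e),0\}^2\,(\varepsilon q-1)\ \ge\ \varepsilon^3q^3-q^2-2q^2\ell(e).$$

Since $c$ is missing at $w$, the $\{a,c\}$-component of $w$ is a path $Q=y_0\dots y_r$ with $y_0=w$ and $r\ge0$. Write $g_i=y_{i-1}y_i$. Call the probe

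- *colliding* if $Q$ contains $u$ or $v$;
- *stuck* if $r\ge K$ and $\sum_{i=1}^{K-1}\ell(g_i)<q$;
- *usable* if it is neither.

In a colliding probe, $w$ is an end of the $\{a,c\}$-component of $u$ or of $v$. So each $e$ has at most $4q^2$ colliding probes.

*Step 2: few probes are stuck.* Let $U$ consist of the vertices of $S$ and one endpoint of each extension. Then $|U|\le2|S|+n_S$.

In a stuck probe, fewer than $1/\delta$ of the edges $g_1,\dots,g_{K-1}$ are not tight. Hence at least $1/\delta$ are tight. Each of these is near $e$, so it meets $S$ or is an extension. In both cases it has an endpoint in $U$. Therefore $Q$ contains at least $1/(2\delta)$ vertices of $U$.

On the other hand, a given vertex lies on $Q$ for at most $2q^3$ probes, counted over all $e\in S$. To see this, choose $(a,c)$, then an end $w$ of the component, then a neighbor $u$ of $w$. The vertex $u$ determines $e$, since $S$ is a matching.

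Double counting shows that at most $4\delta q^3(2|S|+n_S)$ probes are stuck. The number of usable probes is therefore at least
$$(\varepsilon^3q^3-5q^2-8\delta q^3)|S|-2q^2\Lambda_S-4\delta q^3n_S.\tag{2}$$

*Step 3: usable probes give helpful shifts.* Each usable probe distributes a credit of at least $1/q$ among shifts, as follows.

*Case A:* $\sum_{i\le\min(r,K-1)}\ell(g_i)<q$. Since the probe is not stuck, $r\le K-1$. Swap $a$ and $c$ on $Q$. Now $a$ is missing at both $u$ and $w$, and we recolor $uw$ with $a$. This is a shift along $u,y_0,\dots,y_r$ with color sequence $b,a,c,a,\dots$. Give it credit $1/q$.

*Case B:* otherwise. Let $i^*\le\min(r,K-1)$ be the least index with $\sum_{i\le i^*}\ell(g_i)\ge q$. For each $i\le i^*$ and each $s\in A(g_i)$, perform three steps:

1. Recolor $g_i$ with $s$.
2. Swap $a$ and $c$ on $g_1,\dots,g_{i-1}$.
3. Recolor $uw$ with $a$.

If $i\ge2$ then $s\notin\{a,c\}$, so the second step acts on a whole component. For every $i$, the color $a$ is missing at $u$ and $w$ before the third step. Thus the result is proper. It is a shift along $u,y_0,\dots,y_i$, and (S2) holds by the minimality of $i^*$. There are at least $q$ such shifts. Give each of them credit $1/q^2$.

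In both cases $v$ is off the path, so $M(v)$ is unchanged. The set $M(u)$ loses $a\notin M(v)$ and gains $b\in M(v)$. So all these shifts are helpful.

*Step 4: no shift receives more than twice its weight.* A credited shift determines $u$, $e$, $w$ and $a$. Let $k$ be its length.

- If $k=1$, its weight is $1$ and its credit is at most $q\cdot q^{-1}$.
- If $k=2$, its weight is $1/q$. It receives at most $1/q$ from Case A, where $c=c_2$ is forced, and at most $q\cdot q^{-2}$ from Case B.
- If $k\ge3$, it also determines $c=c_2$. It is credited once, by exactly its weight: it has one turn in Case A and two in Case B.

Hence $\frac12W_+$ is at least $1/(4q)$ times (2). The lemma follows from $\varepsilon^3/4=2500\delta$ and $5q/4\le\delta q^2$. ∎

### 3.3 Proof of Proposition 3

Define
$$\Phi_S(\sigma)=2^{\delta q|S|-\Lambda_S(\sigma)},\qquad\Phi=1+\sum_{\text{clusters }S}\Phi_S.$$
For a function $g$ on $X$, let $\mathcal Gg(\sigma)=\sum_\tau W(\sigma,\tau)(g(\tau)-g(\sigma))$.

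Fix $S$ and $\sigma$. Call a shift from $\sigma$ *harmful* if, for some $e\in S$, an endpoint of $e$ acquires a color of $A_\sigma(e)$. By Lemma 5, the harmful shifts have total weight $W_-\le48q\Lambda_S$.

In any shift at most four vertices acquire a color, one color each. Since $S$ is a matching, a harmful shift multiplies $\Phi_S$ by at most $16$. A shift that is not harmful does not increase $\Phi_S$, and if it is also helpful it multiplies $\Phi_S$ by at most $1/2$. By Lemma 6,
$$\frac{\mathcal G\Phi_S}{\Phi_S}\le16W_--\tfrac12W_+\le-2497\,\delta q^2|S|+769\,q\Lambda_S+\delta q^2n_S .$$

If $\Lambda_S\le2\delta q|S|$, the first two terms on the right sum to at most $-2\delta q^2|S|$. Otherwise $\Phi_S\le2^{-\delta q|S|}$, and we use $\Lambda_S\le q|S|$. In both cases,
$$\mathcal G\Phi_S\le\delta q^2\big(n_S-2|S|\big)\Phi_S+769\,q^2|S|\,2^{-\delta q|S|}.\tag{3}$$

We now sum over $S$. If $g$ is an extension of $S$, then $\Phi_{S\cup\{g\}}\ge\Phi_S$. A cluster $S'$ arises as $S\cup\{g\}$ in at most $|S'|$ ways. Therefore
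$$\sum_Sn_S\Phi_S\le\sum_S|S|\Phi_S .$$

Each edge is near at most $R=4q^{K+1}$ edges. Walking around a spanning tree shows that there are at most $R^{2j}$ clusters of size $j$. By (1), we have $\delta q\ge q^{7/8}$ and $K\le3q^{1/8}$. So for $C_0$ large,
$$769\,q^2\sum_{j\ge1}j\,\big(R^22^{-\delta q}\big)^j\le1 .$$

Thus (3) sums to $\mathcal G\Phi\le-\delta q^2(\Phi-1)+1$. If $e_0$ is tight, then $\Phi_{\{e_0\}}\ge1$ and so $\Phi\ge2$. It follows that
$$-\frac{\mathcal G\Phi}{\Phi}\ge\frac{\delta q^2}{2}\,\mathbf 1[e_0\text{ tight}]-1.\tag{4}$$

By the AM–GM inequality,
$$\big(h(\sigma)-h(\tau)\big)^2\ge h(\sigma)^2\Big(1-\frac{\Phi(\tau)}{\Phi(\sigma)}\Big)+h(\tau)^2\Big(1-\frac{\Phi(\sigma)}{\Phi(\tau)}\Big).$$
Since $W$ is symmetric, summing gives
$$\frac12\sum_{\sigma,\tau}W(\sigma,\tau)\big(h(\sigma)-h(\tau)\big)^2\ge\sum_\sigma\frac{-\mathcal G\Phi(\sigma)}{\Phi(\sigma)}\,h(\sigma)^2 .$$
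Combine this with (4) and Lemma 4, and use $2/(\delta q^2)\le1/q$. ∎

## 4. The spectral gap

The Bochner method needs an irreducible chain. We obtain one by allowing blank edges with a weight $z$, which will later tend to zero.

### 4.1 An auxiliary chain

Let $\widehat\Omega$ be the set of maps $\sigma:E\to\{0\}\cup[q]$ in which no two adjacent edges have the same nonzero value. The symbol $0$ means blank and is not a color. For $0<z\le1$, let $\mu_z(\sigma)\propto z^{|\sigma^{-1}(0)|}$, and let $\mu_0=\mu$. Expectations in this section are under $\mu_z$. Put
$$N=5Kq,\qquad B=\frac{64K}{\delta^2},\qquad\rho=\frac{\delta q}{24NB}=\frac{\delta^3}{7680K^2}.$$

A *move* $\varphi=(F,\alpha,\beta)$ replaces the assignment $\alpha$ on an edge set $F$ by $\beta$. It is *applicable* at $\sigma$ if $\sigma|_F=\alpha$ and the result $\varphi\sigma$ lies in $\widehat\Omega$. There are two kinds of moves.

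- **Single moves.** $F$ is one edge and $\alpha\ne\beta$. The rate is $r(\varphi)=z$ if $\beta=0$, and $r(\varphi)=1$ otherwise.
- **Long moves.** $F$ is a path with between $2$ and $K$ edges, $\alpha$ alternates two colors, and $\beta$ swaps them. The rate is $r(\varphi)=\rho$.

The applicable moves that involve no blank are exactly the flips.

Let $\nabla_\varphi f(\sigma)=f(\varphi\sigma)-f(\sigma)$ if $\varphi$ is applicable, and $0$ otherwise. For $z>0$, the generator
$$Lf=\sum_\varphi r(\varphi)\nabla_\varphi f$$
is reversible for $\mu_z$. It is irreducible, because every edge can be made blank. Its Dirichlet form is $\frac12(D_1+\rho D_2)$, where
$$D_1=\mathbb E\sum_{\varphi\text{ single}}r(\varphi)(\nabla_\varphi f)^2,\qquad D_2=\mathbb E\sum_{\varphi\text{ long}}(\nabla_\varphi f)^2 .$$

### 4.2 Routing long moves

The next lemma is a path comparison in the style of [DS]. Fix an orientation $e_1,\dots,e_k$ of the path of each long move. Call an applicable long move *$\lambda$-free* at $\sigma$ if
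$$\ell_\sigma(e_1)\ge\lambda\qquad\text{and}\qquad\ell_\sigma(e_j)\ge\lambda+1\quad(1<j<k).$$
Here $\ell_\sigma$ refers to the full palette $[q]$.

**Lemma 7.** For $1\le\lambda\le q$ and $0\le z\le1$,
$$\mathbb E\sum_{\varphi\ \lambda\text{-free}}(\nabla_\varphi f)^2\le16K(q/\lambda)^2D_1 .$$

*Proof.* Let $\varphi=(F,\alpha,\beta)$ use the colors $a,b$. Each $e_j$ has an endpoint at which both colors are present, so $a,b\notin A_\sigma(e_j)$.

Choose temporary colors successively and uniformly: first $t_1\in A_\sigma(e_1)$, then $t_j\in A_\sigma(e_j)\setminus\{t_{j-1}\}$ for $1<j<k$. Each choice has at least $\lambda$ options. Perform $\varphi$ by the following single moves.

1. Give $e_1$ the color $t_1$.
2. For $j=2,\dots,k-1$, give $e_j$ the color $t_j$, and then give $e_{j-1}$ the color $\beta(e_{j-1})$.
3. Give $e_k$ the color $\beta(e_k)$.
4. Give $e_{k-1}$ the color $\beta(e_{k-1})$.

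This route has fewer than $2K$ steps. All its states are proper and have the same $\mu_z$-weight.

Fix a transition $\tau\to\tau'$ on an edge $e$. We bound the sum, over all $(\sigma,\varphi)$, of the probability that the route uses this transition.

At any step, at most one edge other than $e$ carries a temporary color, and that edge is adjacent to $e$. Let $J$ consist of $e$ and this edge, if there is one. The transition, the kind of step, the set $J$ and the pair $\{a,b\}$ together determine $(\sigma,\varphi)$. Indeed, $F$ is obtained by extending $J$ maximally along edges colored $a$ or $b$ in $\tau$. The kind of step determines $\alpha(e)$, and hence $\alpha$. Finally, $\sigma=\tau$ off $F$.

The transition always reveals at least one of $a,b$, together with the temporary colors in use. This gives the following bounds.

| Kind of step | Choices of $J$ and $\{a,b\}$ | Probability |
|---|---|---|
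| 1 or 4 (each) | $\le q$ | $\le1/\lambda$ |
| either step in 2 (each) | $\le2q^2$ | $\le1/\lambda^2$ |
| 3 (reveals both $a$ and $b$) | $\le2q$ | $\le1/\lambda$ |

The total is at most $4q/\lambda+4q^2/\lambda^2\le8(q/\lambda)^2$. Cauchy–Schwarz along each route completes the proof. ∎

### 4.3 Second differences control tight moves

From now on let $z>0$. Two moves *commute at $\sigma$* if both are applicable, their edge sets are disjoint, and performing both gives an element of $\widehat\Omega$. Summing over ordered pairs, put
$$\mathcal H=\mathbb E\sum_{\varphi,\psi\text{ commuting}}r(\varphi)r(\psi)\big(f(\varphi\psi\sigma)-f(\varphi\sigma)-f(\psi\sigma)+f(\sigma)\big)^2 .$$

For a move $\varphi$, let $\Gamma_\varphi$ be $[q]$ minus the at most two colors that $\varphi$ uses. Call $\varphi$ *tight* at $\sigma$ if it is applicable and some edge of $\varphi$ has at most $\delta q$ colors of $\Gamma_\varphi$ missing at both ends. Put
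$$T=\mathbb E\sum_{\varphi\text{ tight}}r(\varphi)(\nabla_\varphi f)^2 .$$

An applicable long move that is not tight is $(\delta q/2)$-free. So Lemma 7 gives
$$\rho D_2\le T+\rho BD_1.\tag{5}$$

**Lemma 8.** We have
$$T\le\frac{28K}{\delta\rho q^2}\,\mathcal H+\frac Kq\,(D_1+\rho D_2).$$

*Proof.* Fix $\varphi$. Partition the states at which $\varphi$ is applicable according to the set $E'$ of edges with colors in $\Gamma_\varphi$ and the values outside $E'$.

Applicability does not depend on how $E'$ is colored from $\Gamma_\varphi$. So each class is a copy of the set $X$ of all proper colorings $E'\to\Gamma_\varphi$, and $\mu_z$ is constant on it. Every flip in $X$ is a move of rate at least $\rho$. It commutes with $\varphi$, since it uses different edges and different colors.

Apply Proposition 3 on each class to $h=\nabla_\varphi f$, once for each of the at most $K$ edges of $\varphi$ in the role of $e_0$. Sum over the classes with their weights, multiply by $r(\varphi)$, and sum over $\varphi$. ∎

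### 4.4 The Bochner estimate

**Lemma 9.** We have
$$\mathbb E(Lf)^2\ge\tfrac14\mathcal H+\tfrac12\delta q\,(D_1-T)-2D_1-\rho N(D_1+D_2).$$

*Proof.* Expand
$$\mathbb E(Lf)^2=\mathbb E\sum_{\varphi,\psi}r(\varphi)r(\psi)\,\nabla_\varphi f\,\nabla_\psi f,$$
and split the ordered pairs of applicable moves into four classes.

*Commuting pairs.* Such a pair spans a square $\sigma,\varphi\sigma,\psi\sigma,\varphi\psi\sigma$. At each corner, the two moves along the sides commute. By reversibility, the product of the stationary weight and the two rates is the same at all four corners. The four products of differences add up to
$$\big(f(\varphi\psi\sigma)-f(\varphi\sigma)-f(\psi\sigma)+f(\sigma)\big)^2.$$
So this class contributes exactly $\mathcal H/4$.

*Two single moves on the same edge $e$.* Condition on the values off $e$. Let $Y$ be $z$ plus the number of colors not used on edges adjacent to $e$. Let $\bar f$ and $V_e$ be the conditional mean and variance of $f$.

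Summing over the moves on $e$ gives $\sum r(\varphi)\nabla_\varphi f=Y(\bar f-f)$, whose conditional mean square is $Y^2V_e$. The conditional mean of $\sum r(\varphi)(\nabla_\varphi f)^2$ is $2YV_e$. So the edge $e$ contributes
$$\mathbb E\Big[\frac Y2\sum_{\varphi\text{ on }e}r(\varphi)(\nabla_\varphi f)^2\Big].$$
Whenever an applicable move on $e$ is not tight, $Y>\delta q$. Hence this class contributes at least $\frac12\delta q(D_1-T)$.

*Non-commuting single moves on different edges.* These put the same color on two adjacent edges. We argue as in [Haq, LO]. Let $d_{e,c}$ be the change in $f$ when $e$ is given the color $c$, or $0$ if this is not allowed. Two distinct edges share at most one vertex, so the contribution is
$$\mathbb E\sum_{c\in[q]}\Big[\sum_{x\in V}\Big(\sum_{e\ni x}d_{e,c}\Big)^2-2\sum_ed_{e,c}^2\Big]\ge-2D_1 .$$

*Non-commuting pairs that include a long move.* The two moves either share a colored edge or put the same color on adjacent edges. In both cases they have a vertex and a color in common.

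At most $2q$ applicable moves contain a given vertex and use a given color. These are at most $q-1$ flips by (F), at most one move that makes an edge blank, and at most $\Delta$ moves that color a blank edge. So each move has at most $(K+1)\cdot2\cdot2q\le N$ partners in this class.

The partners of a single move are long, and so have total rate at most $\rho N$. The partners of a long move have total rate at most $N$. By $xy\ge-(x^2+y^2)/2$, this class contributes at least $-\rho ND_1-N\rho D_2$. ∎

**Proposition 10.** For every function $f$ on the proper $q$-edge-colorings of $G$,
$$\operatorname{Var}_\mu f\le\frac1{\delta q}\,\mathbb E_\mu\sum_{\varphi\in\mathrm{Fl}(\sigma)}\big(f(\varphi\sigma)-f(\sigma)\big)^2 .$$

*Proof.* First let $z>0$ and let $f$ be any function on $\widehat\Omega$. By (5),
$$-N\rho D_2\ge N\rho D_2-2NT-2\rho NBD_1 .$$
Insert this into Lemma 9, and use $\rho N+2\rho NB\le3\rho NB=\delta q/8$ and $\delta q\le N$. This gives
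$$\mathbb E(Lf)^2\ge\tfrac14\mathcal H+\big(\tfrac38\delta q-2\big)(D_1+\rho D_2)-3NT .$$
By Lemma 8,
$$\mathbb E(Lf)^2\ge\Big(\frac14-\frac{420K^2}{\delta\rho q}\Big)\mathcal H+\Big(\frac38\delta q-2-15K^2\Big)(D_1+\rho D_2).$$

Now $K^2/(\delta\rho)=7680K^4/\delta^4=O(\delta^{-8})$. So by (1), the first coefficient is nonnegative and the second is at least $\delta q/4$. Therefore
$$\mathbb E(Lf)^2\ge\frac{\delta q}{2}\,\mathbb E[-fLf].$$

Applying this to eigenfunctions shows that every nonzero eigenvalue of $-L$ is at least $\delta q/2$. Since $L$ is irreducible,
$$\operatorname{Var}_{\mu_z}f\le\frac{D_1+\rho D_2}{\delta q}\le\frac{D_1+D_2}{\delta q}.$$

Finally, extend a function on the proper colorings by zero to $\widehat\Omega$, and let $z\to0$. Proper colorings exist by Vizing's theorem, so $\mu_z\to\mu$. Every term involving a blank vanishes in the limit, and the remaining moves are the flips. ∎

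## 5. Proofs of the theorems

We use the standard mixing bound [LP, Theorem 12.4]. A reversible chain with nonnegative spectrum, spectral gap $\kappa>0$ and minimum stationary probability $\mu_{\min}$ is within total variation distance $\eta$ of stationarity after $\lceil\kappa^{-1}\log(1/(\eta\mu_{\min}))\rceil$ steps. Here $\mu_{\min}\ge q^{-m}$.

**Proof of Theorem 1.** A flip with $k$ edges is proposed by exactly $k$ pairs $(e,c)$. So each flip is performed with probability $1/(2mq)$. The chain is symmetric and lazy, and its Dirichlet form is
$$\frac1{4mq}\,\mathbb E_\mu\sum_{\varphi\in\mathrm{Fl}(\sigma)}\big(f(\varphi\sigma)-f(\sigma)\big)^2 .$$
By Proposition 10, its spectral gap is at least $\delta/(4m)$. In particular it is irreducible, and the mixing bound follows.

For counting we use the usual product estimator [JVV]. List the edges as $e_1,\dots,e_m$, and let $Z_i$ be the number of proper colorings of $\{e_1,\dots,e_i\}$, with $Z_0=1$. Then
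$$\frac{Z_i}{Z_{i-1}}=\mathbb E\,\ell_\sigma(e_i),$$
where $\sigma$ is a uniform proper coloring of $\{e_1,\dots,e_{i-1}\}$.

Proposition 3 with $\Gamma=[q]$ and $h\equiv1$ shows that $e_i$ is tight with probability at most $1/q$. So $\ell_\sigma(e_i)/q$ lies in $[0,1]$ and has mean at least $\delta/2$.

Each subgraph has maximum degree at most $\Delta$. The sampler therefore applies to it, started from a Vizing coloring. By Hoeffding's inequality, polynomially many approximate samples estimate all $m$ ratios to relative error $\eta/(4m)$ with probability at least $3/4$. The product of these estimates approximates $Z_m$ to relative error $\eta$. Since $1/\delta\le q^{1/8}$, the running time is polynomial in $m$, $q$ and $1/\eta$. ∎

**Proof of Theorem 2.** Here $\varepsilon\ge1/4$, so $1/\delta$ and $K$ are bounded by absolute constants. Put $\lambda=q-2\Delta+1\ge1$.

At most $2\Delta-1$ colors appear at the endpoints of any edge. For an inner edge of an alternating path, at most $2\Delta-2$ appear, because its two neighbors on the path have the same color. So every applicable long move is $\lambda$-free. Proposition 10 and Lemma 7 with $z=0$ give
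$$\operatorname{Var}_\mu f\le\frac{1+16K(q/\lambda)^2}{\delta q}\,D_1 .$$

The Glauber dynamics performs each valid single-edge recoloring with probability at least $1/(mq)$. Its Dirichlet form is therefore at least $D_1/(2mq)$, and its spectral gap is $\Omega(\lambda^2/(q^2m))$. Its spectrum is nonnegative, since it is an average of projections. The mixing bound follows from $q/\lambda\le2\Delta$. ∎

## References

- **[ALO]** D. Abdolazimi, K. Liu, S. Oveis Gharan. A matrix trickle-down theorem on simplicial complexes and applications to sampling colorings. FOCS 2021; arXiv:2106.03845.
- **[BBCG]** D. Bakry, F. Barthe, P. Cattiaux, A. Guillin. A simple proof of the Poincaré inequality for a large class of probability measures. *Electron. Commun. Probab.* 13 (2008).
- **[BCDP]** A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. *J. Funct. Anal.* 232 (2006).
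- **[CCFV]** C. Carlson, X. Chen, W. Feng, E. Vigoda. Optimal mixing for randomly sampling edge colorings on trees down to the max degree. SODA 2025; arXiv:2407.04576.
- **[DHP]** M. Delcourt, M. Heinrich, G. Perarnau. The Glauber dynamics for edge-colorings of trees. *Random Structures & Algorithms* 57 (2020).
- **[DHZ]** R. Duan, H. He, T. Zhang. Dynamic edge coloring with improved approximation. SODA 2019.
- **[DKLP]** L. De Meyer, F. Kardoš, A. Lagoutte, G. Perarnau. An algorithmic Vizing's theorem: toward efficient edge-coloring sampling with an optimal number of colors. arXiv:2501.11541.
- **[DS]** P. Diaconis, L. Saloff-Coste. Comparison theorems for reversible Markov chains. *Ann. Appl. Probab.* 3 (1993).
- **[ER]** K. D. Elworthy, S. Rosenberg. Manifolds with wells of negative curvature. *Invent. Math.* 103 (1991).
- **[Haq]** A. Haqi. Sampling line-graph colorings with constant extra colors. arXiv:2609.27440.
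- **[JVV]** M. Jerrum, L. Valiant, V. Vazirani. Random generation of combinatorial structures from a uniform distribution. *Theoret. Comput. Sci.* 43 (1986).
- **[LO]** A. Li, S. Oveis Gharan. Local-to-global theorems based on cones with applications to graph coloring. arXiv:2610.37721.
- **[LP]** D. Levin, Y. Peres. *Markov Chains and Mixing Times*, 2nd ed. AMS, 2017.
- **[Vig]** E. Vigoda. Improved bounds for sampling colorings. *J. Math. Phys.* 41 (2000).
- **[Viz]** V. G. Vizing. On an estimate of the chromatic class of a $p$-graph. *Diskret. Analiz* 3 (1964).
- **[WSK]** J.-S. Wang, R. Swendsen, R. Kotecký. Antiferromagnetic Potts models. *Phys. Rev. Lett.* 63 (1989).
- **[WZZ]** Y. Wang, C. Zhang, Z. Zhang. Sampling proper colorings on line graphs using $(1+o(1))\Delta$ colors. STOC 2024; arXiv:2307.08080.
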